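\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{latexsym}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Sy}{{\mathfrak S}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\qed}{\qquad $ \Box $}

\title{The Chisini Conjecture for Normal Coverings of Ruled, Toric and Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

This note proves a uniqueness theorem of Chisini type with the optimal
bound on the degree. The covering surface may be singular, the branch curve
may have arbitrary singularities, and the base need not be the plane.

\begin{thm}
\label{main}
Let $B$ be a reduced curve on a non-singular complex projective surface~$Y$.
Assume that one of the following holds:
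\begin{itemize}
\item[\rm a)] $Y=\PP^2$;
\item[\rm b)] $Y$ is a $\PP^1$-bundle over a curve of any genus, and no
  component of~$B$ has self-intersection zero;
\item[\rm c)] $Y$ is toric or abelian, and no component of~$B$ is invariant
  under a one-parameter subgroup of the torus, respectively of~$Y$.
\end{itemize}
Then a simple covering $f:S\to Y$ of degree at least~$5$, with $S$ normal and
with branch curve~$B$, is determined by~$B$ and by which of its local
monodromy transpositions commute at the singular points of~$B$.
If these points are all of type $A$, $D$ or~$E$, then $f$ is determined by~$B$
and the finite set of points over which three or more sheets come together.
\end{thm}

In particular, over each of these bases a branch curve with only nodes and
cusps determines the covering among those with $S$ non-singular or nodal.
For $Y=\PP^2$ and non-singular~$S$, this is the Chisini conjecture.

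Section~1 contains the definitions and an account of earlier work.
Three elementary lemmas are proved in section~2. The first assertion of
Theorem~\ref{main} is deduced from them in sections~3 and~4.
The second assertion and the applications are in section~5.

\medskip
\noindent
{\bf 1. Simple coverings and the Chisini conjecture.}
Let $f:S\to Y$ be a finite morphism of degree~$N$ from a normal irreducible
surface, with non-empty branch curve~$B$. Up to isomorphism over~$Y$, which we
call {\it equivalence}, it is determined by the conjugacy class of its monodromy
$\varphi:\pi_1(Y\setminus B)\to\Sy_N$.
A {\it meridian\/} is a loop that approaches a non-singular point of~$B$ along
some path, goes once around~$B$ in either direction, and returns along the
same path. We call $f$ a {\it simple covering\/} if
\begin{itemize}
\item[i)] $\varphi$ takes every meridian to a transposition;
\item[ii)] $\varphi$ is surjective.
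\end{itemize}
Given i), condition~ii) says that $f$ does not factor through a non-trivial
\'etale covering of~$Y$. It is therefore automatic for rational~$Y$.
The generic morphisms of the classical theory are the simple coverings
of~$\PP^2$ with $N\ge 3$, with $S$ non-singular, and with $B$ an irreducible
curve whose singularities are nodes and ordinary cusps.

Let $f_1$ and $f_2$ be simple coverings with the same branch curve, of
degrees $N_1,N_2$ and with monodromies $\varphi_1,\varphi_2$.
We call a connected open set $U\subset Y$ {\it good\/} if, for any two
meridians $\gamma,\gamma'$ in $U\setminus B$ with a common base point,
$$
\varphi_1(\gamma),\ \varphi_1(\gamma')\mbox{ commute}
\quad\Longleftrightarrow\quad
\varphi_2(\gamma),\ \varphi_2(\gamma')\mbox{ commute}.
$$
The coverings are {\it locally alike\/} if each singular point of~$B$ has a
good neighbourhood. This is weaker than being locally isomorphic. For
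instance, it imposes no condition at a node. The first assertion of
Theorem~\ref{main} means that locally alike coverings are equivalent as soon as
$N_1\ge 5$.

Chisini~\cite{Ch} conjectured that a generic morphism of degree~$\ge5$ can be
recovered from its branch curve. The bound cannot be lowered: the sextic with
nine cusps carries one generic morphism of degree~$3$ and three of
degree~$4$, see~\cite{Ca}. Moishezon~\cite{Mo} treated projections of
non-singular surfaces in~$\PP^3$. Kulikov~\cite{Ku1} derived a numerical
criterion for uniqueness from the Hodge index theorem, and
Nemirovski~\cite{Ne} combined it with the Bogomolov--Miyaoka--Yau inequality
to get uniqueness in degrees~$\ge12$. Kulikov~\cite{Ku3} later settled
the case of generic linear projections.

The same method has been applied to more singular coverings of the plane.
Surfaces with $A$-$D$-$E$ singularities were studied in~\cite{KK}.
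A generalized Chisini conjecture for normal surfaces was stated in~\cite{Ku2}
and verified there when the larger degree is $\ge12$ or~$\le4$.
For non-singular~$S$, the bound~$12$ was extended to several classes of
singularities of~$B$ in \cite{MP} and~\cite{Ku5}; see the survey~\cite{Ku4}.
We know of no earlier result of this kind for other bases.

Our proof uses no inequalities between Chern numbers. If two coverings of the
plane differ, then on every general line of a pencil they already differ along
some segment joining two points of~$B$. The logarithm of the length of the
shortest such segment turns out to be a superharmonic function of the line.
By the minimum principle, this segment must shrink to a singular point of~$B$.
The idea of following the difference of two roots of the equation of~$B$ until
they collide comes from Orevkov's proof~\cite{Or} of the Fulton--Deligne
theorem on nodal curves.

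\medskip
\noindent
{\bf 2. Meridians and chords.}
For a meridian~$\gamma$, let $e_i(\gamma)\in\FF_2^{N_i}$ be the sum of the two
basis vectors interchanged by~$\varphi_i(\gamma)$, and put
$e(\gamma)=(e_1(\gamma),e_2(\gamma))\in\FF_2^{N_1+N_2}$.
The standard scalar product $e_i(\gamma)\cdot e_i(\gamma')$ vanishes exactly
when $\varphi_i(\gamma)$ and $\varphi_i(\gamma')$ commute.
Call $\gamma$ and $\gamma'$ {\it orthogonal\/} if $e(\gamma)\cdot e(\gamma')=0$.
Thus a set is good if and only if the meridians in it are pairwise orthogonal.

Conjugation of transpositions obeys the Picard--Lefschetz formula
$$
e_i(\gamma\gamma'\gamma^{-1})
=e_i(\gamma')+\bigl(e_i(\gamma)\cdot e_i(\gamma')\bigr)\,e_i(\gamma).
$$
For orthogonal meridians the coefficient does not depend on~$i$, so that
\begin{equation}
\label{pl}
e(\gamma\gamma'\gamma^{-1})\in e(\gamma')+\FF_2\,e(\gamma).
\end{equation}

\begin{lem}
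\label{conj}
Let $\gamma_1,\dots,\gamma_k$ be pairwise orthogonal meridians.
\begin{itemize}
\item[\rm i)] All conjugates of the $\gamma_j^{\pm1}$ in the group
  $\langle\gamma_1,\dots,\gamma_k\rangle$ are pairwise orthogonal.
\item[\rm ii)] If a meridian $\gamma_0$ is orthogonal to
  $\gamma_1,\dots,\gamma_{k-1}$, and if
  $w\in\langle\gamma_1,\dots,\gamma_{k-1}\rangle$, then
  $e(\gamma_0)\cdot e(w\gamma_kw^{-1})=e(\gamma_0)\cdot e(\gamma_k)$.
\end{itemize}
\end{lem}

\noindent
{\it Proof.}
The vectors $e(\gamma_1),\dots,e(\gamma_k)$ span a totally isotropic
subspace~$V$. We claim that for a word~$w$ in the~$\gamma_i^{\pm1}$, the vector
$e(w\gamma_jw^{-1})-e(\gamma_j)$ is a linear combination of the vectors of the
letters of~$w$. This follows by induction on the length of~$w$:
the vector obtained at each step lies in~$V$, so (\ref{pl})~applies to the next
letter. The claim implies both statements.\qed

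\medskip
Let $G\subset\Sy_{N_1}\times\Sy_{N_2}$ be the image of $(\varphi_1,\varphi_2)$.
In sections~3 and~4 we show that locally alike coverings, whatever their
degrees, have the following property:
\begin{itemize}
\item[$(*)$] the images of some non-empty set of pairwise orthogonal meridians
  generate a normal subgroup of~$G$.
\end{itemize}
The next lemma shows that this suffices. The {\it cubic resolvent\/} of a
simple covering of degree~$4$ is obtained by composing its monodromy with
$\Sy_4\to\Sy_3$. A covering of degree~$3$ is its own cubic resolvent.

\begin{lem}
\label{group}
Assume $(*)$. If $N_1\ge5$, then $f_1$ and $f_2$ are equivalent.
If $N_1\in\{3,4\}$, then $N_2\in\{3,4\}$ and the cubic resolvents of $f_1$
and $f_2$ are equivalent.
\end{lem}

\noindent
{\it Proof.}
Let $H$ be the normal subgroup in question, and let $M$ be the set of
$H$-conjugates of its given generators. Each projection of~$H$ is a normal
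subgroup of~$\Sy_{N_i}$ containing a transposition, so it is the whole group.
Hence $M$ projects onto the set of all transpositions of either factor.
By Lemma~\ref{conj}, for $(s,t),(s',t')\in M$ the transpositions $s,s'$ commute
if and only if $t,t'$ do.

Let $K_2=\{h:(1,h)\in H\}$, and define $K_1$ similarly. If $h\in K_2$ and
$(s,t)\in M$, then $(s,hth^{-1})\in M$. Therefore $t$ and $hth^{-1}$ commute
with the same transpositions. For $N_2=3$ or $N_2\ge5$ this forces
$hth^{-1}=t$ for all~$t$, so $h=1$. For $N_2=4$ it forces $h$ into the Klein
four-group. For $N_2=2$ we have $h=1$, because the two components of an element
of~$H$ have equal signs. The same applies to~$K_1$.

By Goursat's lemma, $H$ is the preimage of the graph of an isomorphism
$\Sy_{N_1}/K_1\to\Sy_{N_2}/K_2$. If $N_1\ge5$, it follows that $N_1=N_2$ and
that $H$ is the graph of an automorphism. This automorphism preserves
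transpositions and is therefore inner. After renumbering the sheets, $H$ is the
diagonal. The diagonal is its own normalizer, since $\Sy_{N_1}$ has trivial
centre. Thus $G=H$ and $\varphi_1=\varphi_2$.
If $N_1\in\{3,4\}$, then $N_2\in\{3,4\}$, and the same argument applies to the
images of $H$ and~$G$ in $\Sy_3\times\Sy_3$.\qed

\medskip
Now let $\Delta\subset\CC$ be a convex open set with a smooth map to~$Y$ that
is transversal to~$B$. By transversality we always mean, in particular, that
the singular points of~$B$ are avoided. Suppose that the preimage
$P\subset\Delta$ of~$B$ is finite. Pulling back the coverings, we can speak of
good open subsets of~$\Delta$.

A {\it chord\/} is a segment joining two distinct points of~$P$; it may contain
other points of~$P$. A chord is {\it good\/} if it has a good neighbourhood
in~$\Delta$, and {\it bad\/} otherwise. A bad chord is {\it minimal\/} if all
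chords properly contained in it are good.

\begin{lem}
\label{chords}
{\rm i)} If all chords are good, then $\Delta$ is good.

{\rm ii)} Let the map to~$Y$ be perturbed slightly near a chord, so that the
points of~$P$ move continuously and the chord moves with its ends. Then a good
chord remains good, and a minimal bad chord remains bad.
\end{lem}

\noindent
{\it Proof.}
Let $y_0,\dots,y_k$ be the points of~$P$ in a convex open set $U\subset\Delta$,
and suppose that $\re y_0<\dots<\re y_k$. The group
$\pi_1(U\setminus P)=\pi_1(\CC\setminus\{y_0,\dots,y_k\})$ is generated by the
meridians $\gamma_0,\dots,\gamma_k$ that descend vertically from far above.
Every meridian is conjugate to some~$\gamma_j^{\pm1}$.
A path that follows the interior of the chord $[y_i,y_j]$, with small detours
around the points of~$P$, stays in the strip $\re y_i<\re y<\re y_j$.
Hence every neighbourhood of this chord contains a pair of meridians that is
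simultaneously conjugate to
\begin{equation}
\label{pair}
(\gamma_i,\ w\gamma_jw^{-1})\quad\mbox{for some }
w\in\langle\gamma_{i+1},\dots,\gamma_{j-1}\rangle .
\end{equation}

To prove~i), take $U=\Delta$ and rotate it so that the real parts are distinct.
The pairs~(\ref{pair}) are orthogonal by assumption. By Lemma~\ref{conj}\,ii)
and induction on $j-i$, so are all pairs $\gamma_i,\gamma_j$.
Then $\Delta$ is good by Lemma~\ref{conj}\,i).

To prove~ii), make the chord horizontal. Take for~$U$ a thin convex
neighbourhood whose closure meets~$P$ only in the points $y_0,\dots,y_k$ of the
chord. Under a small perturbation the real parts stay distinct, so the
monodromies of $\gamma_0,\dots,\gamma_k$ do not change.
If the chord is good, these meridians are pairwise orthogonal, and $U$ remains
good. If it is a minimal bad chord, then $\gamma_0,\gamma_k$ is the only
non-orthogonal pair among them. By Lemma~\ref{conj}\,ii), the pair~(\ref{pair})
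attached to the perturbed chord $[y_0,y_k]$ is not orthogonal either.\qed

\medskip
\noindent
{\bf 3. The shortest bad chord.}
In this section and the next, $f_1$ and $f_2$ are locally alike. Then every
point of~$Y$ has a good neighbourhood. Fix a Riemannian metric on~$Y$.
By compactness,
\begin{equation}
\label{small}
\mbox{every subset of $Y$ of small enough diameter lies in a good set.}
\end{equation}

\smallskip
\noindent
{\it Proof of\/ $(*)$ in cases\/ {\rm a)} and\/ {\rm b)}.}
Blowing up a point of $\PP^2\setminus B$ reduces a) to~b).
So let $Y\to C$ be a $\PP^1$-bundle with fibres~$F_x$. We measure lengths in
the fibres in one of two ways. For the plane only the first is needed, with
$n=1$.

\smallskip
{\it The Euclidean case: there is a section $A$ with $A^2=-n\le0$.}
Then $Y\setminus A$ is a bundle of affine lines, whose translations form a line
bundle~$L$ of degree~$n$. Give $L$ a Hermitian metric whose curvature is
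positive if $n>0$ and zero if $n=0$. Chords are taken in the affine lines
$F_x\setminus A$, and the length of $[y,y']$ is
$$
\ell=\|y-y'\|.
$$

{\it The spherical case: all sections have positive self-intersection.}
Then $Y$ is the projectivization of a stable vector bundle. By the
Narasimhan--Seshadri theorem (\cite{NS}, \cite{Do}), it has holomorphic local
trivializations with constant transition functions in~$PU(2)$. The fibres are
thus round spheres. By a chord we now mean the shorter great circle arc between
two distinct, non-antipodal points of $B\cap F_x$. We put
$$
\ell=\frac{|y-y'|}{\sqrt{(1+|y|^2)(1+|y'|^2)}}<1,
$$
which is an increasing function of the arc length.
Central projection turns an open hemisphere into a plane and arcs into
segments, so Lemma~\ref{chords} applies in every open hemisphere.
No branch $y(x)$ of~$B$ is constant in these trivializations. Indeed, the
component containing it would be a compact leaf of the flat connection. Its
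normal bundle would be flat, and its self-intersection zero.

\smallskip
Choose a finite set $K\subset C$ outside which $B\to C$ is an unramified
covering; in the Euclidean case, require this of $B\cup A$. Over $C\setminus K$,
the ends of a chord are locally holomorphic functions of~$x$. In both cases
$\log\ell$ is therefore a superharmonic function of~$x$. It can be locally
constant only in the Euclidean case with $n=0$.

Suppose that $(*)$ fails. Over $C\setminus K$, the complement of~$B$ is a
locally trivial fibration, so the image of $\pi_1(F_x\setminus B)$ in~$G$ is
normal. This image is non-trivial, because $B$ has no fibre components and
hence meets~$F_x$. It follows that $\pi_1(F_x\setminus B)$ cannot be generated
by pairwise orthogonal meridians. In the Euclidean case,
Lemma~\ref{chords}\,i) now gives a bad chord in every~$F_x$ with $x\notin K$.

In the spherical case there is a bad chord in at least one such fibre.
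To see this, note that two non-constant holomorphic branches cannot be antipodal
on an open set. So we can choose $x\notin K$ with no antipodal pairs in
$B\cap F_x$. Take a general point $q\in F_x$. The meridians along the shortest
arcs from~$q$ generate $\pi_1(F_x\setminus B)$, and any two of them lie in a
common open hemisphere. If all chords were good, these meridians would be
pairwise orthogonal.

For $x\in C\setminus K$, put
$$
m(x)=\min\{\log\ell(\sigma):\ \sigma\subset F_x\mbox{ is a bad chord}\}.
$$
In the spherical case, put $m(x)=0$ if $F_x$ has no bad chord. Then $m\le0$
in that case, with strict inequality somewhere.

We claim that {\it $m$ is superharmonic.} By Lemma~\ref{chords}\,ii), every bad
chord near~$F_{x_0}$ is the continuation either of a bad chord in~$F_{x_0}$ or
of an antipodal pair. Hence $m$ is lower semicontinuous.
A shortest bad chord $\sigma_{x_0}\subset F_{x_0}$ is minimal, so its
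continuation~$\sigma_x$ is bad for $x$ near~$x_0$. Thus
\begin{equation}
\label{touch}
m(x)\le\log\ell(\sigma_x)\ \mbox{ near }x_0,\qquad
m(x_0)=\log\ell(\sigma_{x_0}).
\end{equation}
Consequently $m(x_0)$ is at least the mean of~$m$ over any small circle
about~$x_0$. If $F_{x_0}$ has no bad chord, the same inequality follows from
$m\le0$. This proves the claim.

The diameter of a chord in~$Y$ is at most a constant times~$\ell$. In the
Euclidean case this holds because the Euclidean metric of~$\CC$ dominates the
spherical one. By~(\ref{small}), $m$ is bounded below. It therefore extends
across~$K$ as a superharmonic function on the compact curve~$C$, and so it is
constant. Now (\ref{touch}) and the minimum principle show that
$\ell(\sigma_x)$ is constant near~$x_0$ for every shortest bad
chord~$\sigma_{x_0}$. This is a contradiction, except in the Euclidean case
with $n=0$.

In that case, consider the finite covering of $C\setminus K$ formed by all
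oriented chords. The bad chords with $\log\ell=m$ form a non-empty subset of it.
This subset is open by what we have just seen, and closed because good chords
remain good. Hence the initial points of these chords sweep out all but
finitely many points of a component $B_1\ne A$ of~$B$. Write
$B_1\equiv aA+bF_x$. Since $B_1^2=2ab\ne0$, we have $B_1\cdot A=b\ne0$, so
$B_1$ meets~$A$ at some point~$p$. As the initial point tends to~$p$, its
affine coordinate tends to infinity, while the length of the chord stays
constant. The whole chord therefore tends to~$p$, which
contradicts~(\ref{small}).\qed

\medskip
\noindent
{\bf 4. Toric and abelian surfaces.}
Here we replace the chords in the fibres by straight segments in the universal
covering of the group.

\smallskip
\noindent
{\it Proof of\/ $(*)$ in case\/ {\rm c)}.}
Let $T\subset Y$ be the open torus, or $Y$ itself if $Y$ is abelian. We write
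$T$ additively. Let $\exp:\CC^2\to T$ be the universal covering, and put
$\widetilde B=\exp^{-1}(B)$. By assumption, every component of~$B$ meets~$T$,
and $\widetilde B$ contains no complex line.

Call a real segment in~$\CC^2$ with distinct ends on~$\widetilde B$
{\it transversal\/} if it meets $\widetilde B$ only at non-singular points and
is not tangent to~$\widetilde B$ there. Such a segment is a chord in every real
plane~$\Pi$ that contains it and is transversal to~$\widetilde B$ along it.
The complex line through the segment is one such plane.
Moving $\Pi$ parallel to itself, we see that the segment has arbitrarily small
neighbourhoods $W\subset\CC^2$ such that $(W,W\cap\widetilde B)$ is homeomorphic
to the product of its section by~$\Pi$ with a disc. So whether the segment is
good does not depend on~$\Pi$.

\smallskip
{\it Step\/ $1$. For almost every $u\in\CC^2$, all segments $[y,y+tu]$, $t>0$,
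with ends on~$\widetilde B$ are transversal and good.}

The difference map $(B\cap T)\times(B\cap T)\to T$ is a finite unramified
covering over the complement of a proper algebraic subset $Z\subset T$.
In particular, a pair over $T\setminus Z$ consists of non-singular points.
Since $\widetilde B$ contains no line, the pairs $(y,y')$ of non-singular points
of~$\widetilde B$ such that $y'-y$ is tangent to~$\widetilde B$ at $y$ or
at~$y'$ form an analytic set of dimension at most~$1$. Consider the real rays
from the origin through the differences of these pairs and through the points of
$\exp^{-1}(Z)$. Their union has measure zero. Take $u$ outside it.

All the segments in question are then transversal. Up to deck transformations
they form finitely many continuous families
$$
\sigma_j(t)=[\,y_j(t),\ y_j(t)+tu\,],\qquad 0<t<\infty.
$$
The vector field~$u$ extends to~$Y$, so the image of $\sigma_j(t)$ in~$Y$ has
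diameter~$O(t)$. By~(\ref{small}), $\sigma_j(t)$ is good for small~$t$.

Suppose that some $\sigma_j(t)$ is bad, and let $t_0>0$ be the infimum of
such~$t$. The chords properly contained in $\sigma_j(t_0)$ are of the form
$\sigma_i(t)$ with $t<t_0$, so they are good. If $\sigma_j(t_0)$ were bad, it
would stay bad for slightly smaller~$t$, by Lemma~\ref{chords}\,ii). Hence all
the $\sigma_j(t_0)$ are good. But then all the $\sigma_j(t)$ are good for $t$
near~$t_0$, contrary to the choice of~$t_0$.

\smallskip
{\it Step\/ $2$. Every transversal segment is good.}

Otherwise there is a minimal bad one, $[y,y']$. It stays bad when $y$ and~$y'$
move slightly along~$\widetilde B$. As $\widetilde B$ contains no line, we can
move them to points with non-parallel tangents. There the map
$(y,y')\mapsto y'-y$ is open, so a further small move makes $y'-y$ one of the
vectors~$u$ of Step~1. This is a contradiction.

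\smallskip
{\it Step\/ $3$. Property $(*)$ holds.}

The image $H$ of $\pi_1(\CC^2\setminus\widetilde B,q)$ in~$G$ is a non-trivial
normal subgroup, because $\exp$ is a Galois covering and $\pi_1(T\setminus B)$
maps onto $\pi_1(Y\setminus B)$. Represent generators of~$H$ by finitely many
polygonal loops, and fill these with triangles having~$q$ as a vertex.
By Sard's theorem, almost every translate of a real plane is transversal
to~$\widetilde B$. So after a small move of~$q$ and of the other vertices, each
triangle meets $\widetilde B$ transversally, at interior points no two of which
are collinear with~$q$. It follows that $H$ is generated by the images of
meridians $\gamma_1,\dots,\gamma_r$ that run along straight segments $[q,y_i]$.
Each of these segments meets $\widetilde B$ only at the non-singular
point~$y_i$, and is not tangent to it there. These properties persist when $q$
and the points $y_i\in\widetilde B$ move slightly.

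We can arrange that, for all $i\ne j$, the points $q,y_i,y_j$ span a real plane
transversal to~$\widetilde B$ along the triangle $qy_iy_j$. Indeed, this
condition is open, and we check that it is dense. First move $y_i,y_j$ so that
$y_j-y_i$ is tangent to~$\widetilde B$ at neither point. Next move~$q$ so that
the plane is transversal at $y_i$ and~$y_j$. Finally pass to a general nearby
translate of the plane. It still passes near~$q$ and meets~$\widetilde B$ near
$y_i$ and~$y_j$.

Apply Step~2 and Lemma~\ref{chords}\,i) to a small convex neighbourhood of the
triangle in its plane. We find that $\gamma_i$ and $\gamma_j$ are
orthogonal.\qed

\medskip
By Lemma~\ref{group}, this proves the first assertion of Theorem~\ref{main}.
Two transpositions of~$\Sy_4$ commute exactly when their images in~$\Sy_3$ do,
so we also obtain a description of all exceptions in lower degrees.

\begin{thm}
Let $Y$ and $B$ be as in Theorem\/~{\rm\ref{main}}. Two simple coverings of
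degrees at least~$3$ with branch curve~$B$ are locally alike if and only if
either they are equivalent, or both have degree at most~$4$ and their cubic
resolvents are equivalent.
\end{thm}

\medskip
\noindent
{\bf 5. Branch curves with simple singularities.}
Let $\Theta(f)$ be the set of points over which a simple covering~$f$ has a
point of local degree~$\ge3$. The local monodromy group at $p\in B$ is generated
by transpositions, so it is the product of the symmetric groups of its orbits.
The sizes of the orbits are the local degrees over~$p$. Thus $p\in\Theta(f)$ if
and only if this group is non-abelian.

\smallskip
\noindent
{\it End of the proof of Theorem\/}~\ref{main}.
Let $B$ have only $A$-$D$-$E$ singularities, and let $\Theta(f_1)=\Theta(f_2)$.
We must show that the coverings are locally alike. There is nothing to check
outside~$\Theta(f_1)$. It remains to see that at a point $p\in\Theta(f)$, the
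germ $(B,p)$ alone determines which meridians have commuting monodromies.

The germ has multiplicity at most~$3$, so its local fundamental group is
generated by at most three meridians. The local monodromy group is therefore
$\Sy_3$, $\Sy_3\times\Sy_2$ or~$\Sy_4$. Each of these groups maps onto~$\Sy_3$
so that transpositions go to transpositions or to~$1$, and two transpositions
commute if and only if their images do. Let $B'$ be the union of the branches of
$(B,p)$ whose meridians do not go to~$1$. We obtain an epimorphism~$\psi$ from
the local fundamental group of~$B'$ onto~$\Sy_3$ that takes all meridians to
transpositions. It suffices to show that $B'$ and $\ker\psi$ are unique.

We argue as for Fox colourings of links. The restriction of~$\psi$ to the
subgroup of even elements maps onto $\ZZ/3$ and kills the squares of meridians.
So it factors through the first homology group of the link of the Du Val
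singularity $z^2=h(x,y)$, where $B'=\{h=0\}$. This group is cyclic of order
$k+1$ for~$A_k$, and has order $4,3,2,1$ for $D_k,E_6,E_7,E_8$, respectively.
Hence $B'$ is of type $A_{3j-1}$ or~$E_6$, and it determines $\ker\psi$.

Finally, a simple germ contains at most one union of branches of these types.
Indeed, the only singular proper unions of branches are $A_{k-3}$ and nodes
in~$D_k$, and $A_2$ in~$E_7$.\qed

\medskip
At a node of~$B$, the two local transpositions are disjoint or equal.
Accordingly, $S$ is non-singular over the node or has a point of type~$A_1$.
At an ordinary cusp, they generate~$\Sy_3$ or are equal. Accordingly, $S$ is
non-singular over the cusp or has a point of type~$A_2$.
If $B$ has no other singularities, then $\Theta(f)$ consists of the cusps with
no $A_2$-point above them. The same description holds for the generic coverings
with $A$-$D$-$E$ singularities of~\cite{KK}, since by definition these have local
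degree~$3$ only over ordinary cusps and no higher local degrees.
This gives two corollaries.

\begin{cor}
Let $Y$ and $B$ be as in Theorem\/~{\rm\ref{main}}, and let $B$ have only nodes
and ordinary cusps. Let $f_i:S_i\to Y$, $i=1,2$, be simple coverings with branch
curve~$B$ such that $S_1$ and $S_2$ have at most ordinary double points.
If $\deg f_1\ge5$, then $f_1$ and $f_2$ are equivalent.
In particular, the Chisini conjecture is true.
\end{cor}

\begin{cor}
\label{ade}
A generic covering of the plane with $A$-$D$-$E$ singularities and of
degree~$\ge5$ is determined by its branch curve and the images of its
$A_2$-points.
\end{cor}

Kulikov's generalized Chisini conjecture (\cite{Ku2}; see also Conjecture~3.18
in~\cite{FL}) assumes that the full singular loci of $S_1$ and~$S_2$ have the same
image. Corollary~\ref{ade} settles the degrees $5,\dots,11$ left open
in~\cite{Ku2}. It also shows that the assumption is superfluous at the nodes.

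\medskip
\noindent
{\bf Remarks}

\noindent
$1^\circ$ Kulikov~\cite{Ku4} asks which coverings of the plane are determined
by their passports, that is, by the branch curve, the type of the generic
ramification and the local monodromy homomorphisms. By Theorem~\ref{main}, all
simple coverings of degree~$\ge5$ are.

\smallskip
\noindent
$2^\circ$ The condition on~$B$ in case~b) cannot be dropped, even if $S$ and $B$
are non-singular and irreducible. Let $Y=(\PP^1\times E)/(\ZZ/k)$, where the
group acts faithfully by rotations on~$\PP^1$ and by translations on an elliptic
curve~$E$. Then $Y$ is ruled over $E/(\ZZ/k)$. It also has an elliptic fibration
over~$\PP^1$ with two fibres of multiplicity~$k$. Let $B$ be any other fibre.
The group $\pi_1(Y\setminus B)$ maps onto $\ZZ/k*\ZZ/k$, and a meridian goes to
the product of the two generators. The transposition $(12)$ is the product of an
$N$-cycle and an $(N-1)$-cycle that generate~$\Sy_N$. Hence $B$ is the branch
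curve of a simple covering of every degree~$N$ such that $N(N-1)$ divides~$k$.

\smallskip
\noindent
$3^\circ$ Some local data are needed in Theorem~\ref{main}. Manfredini and
Pignatelli~\cite{MP} constructed, for every $t\ge1$, simple coverings of the
plane of degrees $4t+1$ and $4t+2$ by non-singular surfaces with the same branch
curve. In Corollary~\ref{ade}, the $A_2$-points are needed at least to exclude
the double plane branched along~$B$. Our argument does not decide whether they
are still needed when both coverings have degree~$\ge5$.

\begin{thebibliography}{99}

\bibitem{Ca}
F.~Catanese, {\it On a problem of Chisini}, Duke Math. J. {\bf 53} (1986), 33--42.

\bibitem{Ch}
O.~Chisini, {\it Sulla identit\`a birazionale delle funzioni algebriche di due
variabili dotate di una medesima curva di diramazione},
Rend. Ist. Lombardo {\bf 77} (1944), 339--356.

\bibitem{Do}
S.\,K.~Donaldson, {\it A new proof of a theorem of Narasimhan and Seshadri},
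J. Differential Geom. {\bf 18} (1983), 269--277.

\bibitem{FL}
M.~Friedman, M.~Leyenson, {\it On ramified covers of the projective plane I:
Segre's theory and classification in small degrees}, arXiv:0903.3359.

\bibitem{KK}
V.\,S.~Kulikov, Vik.\,S.~Kulikov, {\it Generic coverings of plane with
A-D-E-singularities}, arXiv:math/0002174.

\bibitem{Ku1}
Vik.\,S.~Kulikov, {\it On Chisini's conjecture},
Izv. Math. {\bf 63} (1999), 1139--1170.

\bibitem{Ku2}
Vik.\,S.~Kulikov, {\it Generalized Chisini's conjecture},
Proc. Steklov Inst. Math. {\bf 241} (2003), 110--119.

\bibitem{Ku3}
Vik.\,S.~Kulikov, {\it On Chisini's conjecture. II},
Izv. Math. {\bf 72} (2008), 901--913.

\bibitem{Ku4}
Vik.\,S.~Kulikov, {\it Theorems of Chisini type}, arXiv:2306.10481.

\bibitem{Ku5}
Vik.\,S.~Kulikov, {\it On quasi-generic covers of the projective plane},
Sb. Math. {\bf 215} (2024), 206--233.

\bibitem{MP}
S.~Manfredini, R.~Pignatelli, {\it Chisini's conjecture for curves with
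singularities of type $x^n=y^m$}, Michigan Math. J. {\bf 50} (2002), 287--312.

\bibitem{Mo}
B.~Moishezon, {\it Stable branch curves and braid monodromies},
Lecture Notes in Math. {\bf 862}, Springer, 1981, 107--192.

\bibitem{NS}
M.\,S.~Narasimhan, C.\,S.~Seshadri, {\it Stable and unitary vector bundles on a
compact Riemann surface}, Ann. of Math. {\bf 82} (1965), 540--567.

\bibitem{Ne}
S.~Nemirovski, {\it A remark on the Chisini conjecture}, arXiv:math/0001113;
published as {\it Kulikov's theorem on the Chisini conjecture},
Izv. Math. {\bf 65} (2001), 71--74.

\bibitem{Or}
S.\,Yu.~Orevkov, {\it The fundamental group of the complement of a plane
algebraic curve}, Math. USSR-Sb. {\bf 65} (1990), 267--277.

\end{thebibliography}

\end{document}
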